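# Cutoff at every bias for the asymmetric simple exclusion process and the biased card shuffling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotic mixing times of the biased card shuffling and of the asymmetric simple exclusion process (ASEP) on a segment of length $N$, when the bias $b$ and the number of particles $k$ depend arbitrarily on $N$. The shuffle always has cutoff, at time $(2bN+\log N)/(b^2+\pi^2/N^2)$. The ASEP with $k\le N/2$ particles has cutoff if and only if $k+bN\to\infty$, at an explicit time. This proves a conjecture of Labbé and Lacoin on the regime $b\asymp(\log k)/N$ and extends it to positive densities. The proofs use the Hopf–Cole transform, a Lyapunov function for coupled interfaces, censoring, and the commutation of left and right multiplication in the Hecke algebra.

## 1. Introduction

A sequence of Markov chains has cutoff when its distance to equilibrium falls from one to zero in a time that is negligible compared with the mixing time. Two basic test cases are the exclusion process on a segment, whose particles jump right at rate $p$ and left at rate $q=1-p$, and the shuffle by biased adjacent transpositions, which projects onto it.

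Both chains are understood when the bias $b=p-q$ is fixed. For $b=0$, Lacoin [Lac16] proved cutoff on the scale $N^2\log N$, where the last obstacle to mixing is at the level of equilibrium fluctuations. For $b>0$, Labbé and Lacoin [LL19] proved cutoff on the scale $N$, at the time when the density profile stops moving. They suggested that cutoff should persist in all intermediate regimes.

In [LL20] they confirmed this for the ASEP when $bN$ is much larger or much smaller than $\log k$. Two problems remained.

- When $bN\asymp\log k$, the two mechanisms act on the same time scale. A value of the mixing time was conjectured in [LL20] for vanishing density, and none was proposed for positive density.
- For the card shuffling with small bias, the coupling of [LL20] is unavailable, and the symmetry which makes all initial conditions equivalent at $b=0$ is lost.

We solve both problems. The result is one formula for each chain, valid over the whole range of parameters.

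## 2. Model and results

### 2.1 Biased card shuffling

Let $p\in[1/2,1]$, $q=1-p$, $b=p-q$ and $\lambda=p/q$. Write $[\![a,a']\!]=[a,a']\cap\mathbb Z$. For $\sigma\in\mathcal S_N$, let $\sigma^{i,+}$ and $\sigma^{i,-}$ be obtained by putting the cards in positions $i,i+1$ in increasing and decreasing order respectively. The shuffle has generator
$$\mathcal L_Nf(\sigma)=\sum_{i=1}^{N-1}\big(pf(\sigma^{i,+})+qf(\sigma^{i,-})-f(\sigma)\big).$$
It is reversible for the Mallows measure $\mu_N(\sigma)\propto\lambda^{-\mathrm{inv}(\sigma)}$, where $\mathrm{inv}$ counts inversions. For $p=1$ this is the Dirac mass at the identity. The spectral gap is [LL19, LP16]
$$\gamma=\gamma_N=1-2\sqrt{pq}\cos(\pi/N),$$
and $\gamma\sim\frac12(b^2+\pi^2/N^2)$ when $b\to0$.

Let $d^N(t)$ be the total variation distance to $\mu_N$ at time $t$ from the worst initial condition, and let $T^N_{\rm mix}(\varepsilon)=\inf\{t:d^N(t)<\varepsilon\}$. Cutoff means that $T^N_{\rm mix}(\varepsilon)\sim T^N_{\rm mix}(1/4)$ for all $\varepsilon\in(0,1)$.

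**Theorem 1.** *For every sequence $p=p_N\in[1/2,1]$ and every $\varepsilon\in(0,1)$,*
$$T^N_{\rm mix}(\varepsilon)\sim\frac{2bN+\log N}{b^2+\pi^2/N^2}.\tag{2.1}$$
*If moreover $b=o(N^{-1/2})$, then for all large $N$,*
$$\Big|\gamma\,T^N_{\rm mix}(\varepsilon)-\tfrac12\log(N\lambda^N)\Big|\le14\log(bN+\log N).\tag{2.2}$$

In particular, the cutoff window is $O(\gamma^{-1}\log\log N)$ when $bN$ is at most a power of $\log N$. This includes the symmetric shuffle.

### 2.2 Asymmetric simple exclusion process

The image of the shuffle under $\eta(x)=\mathbf 1_{\{\sigma(x)>N-k\}}$ is the ASEP with $k$ particles. We denote its generator, equilibrium measure, distance to equilibrium and mixing time by $\mathcal L_{N,k}$, $\mu_{N,k}$, $d^{N,k}$ and $T^{N,k}_{\rm mix}$. Its spectral gap is also $\gamma$, and $d^{N,k}\le d^N$. By particle–hole symmetry it suffices to consider $k\le N/2$. Set
$$t_{N,k}=\frac1{b^2+\pi^2/N^2}\times\begin{cases}\Big(\sqrt{bk+\frac12\log k}+\sqrt{b(N-k)}\Big)^2&\text{if }\log k\le2b(N-2k),\\[4pt]2bN+\log k&\text{otherwise.}\end{cases}$$

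**Theorem 2.** *Let $p=p_N\in[1/2,1]$ and $k=k_N\in[\![1,N/2]\!]$ be arbitrary. The ASEP has cutoff if and only if $k+bN\to\infty$. In that case $T^{N,k}_{\rm mix}(\varepsilon)\sim t_{N,k}$ for every $\varepsilon\in(0,1)$.*

When $k\to\infty$, $k/N\to\alpha$ and $bN/\log k\to\beta\in(0,\infty)$, the theorem gives
$$\frac{\log k}{N^2}\,T^{N,k}_{\rm mix}(\varepsilon)\longrightarrow\begin{cases}\beta^{-2}\Big(\sqrt{\alpha\beta+\frac12}+\sqrt{(1-\alpha)\beta}\Big)^2&\text{if }2\beta(1-2\alpha)\ge1,\\[4pt]2\beta^{-1}+\beta^{-2}&\text{otherwise.}\end{cases}$$
The case $\alpha=0$ is the conjecture of [LL20].

### 2.3 Relation to earlier work

The order of the mixing time was found in [Wil04] for $b=0$, in [BBHM05] for fixed $b>0$, and in [LP16] for the ASEP with vanishing bias. For fixed $b>0$, the limit profile is known for the ASEP at positive density [BN22] and for the shuffle [Zha24]. Those results are finer than ours where they apply. We do not determine the exact window or the profile for vanishing bias.

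We use the following published results for the regimes that they cover. Put $\tau(\alpha)=(\sqrt\alpha+\sqrt{1-\alpha})^2$.

**Theorem A** ([LL19, Theorems 1, 2 and Section 4.2]). *Fix $p\in(1/2,1]$ and let $k/N\to\alpha\in[0,1/2]$. Then $T^N_{\rm mix}(\varepsilon)\sim2N/b$ and $T^{N,k}_{\rm mix}(\varepsilon)\sim\tau(\alpha)N/b$. Moreover, for each $\delta\in(0,1)$ there is $c>0$ such that the following holds with probability tending to one. At time $(1-\delta)\tau(\alpha)N/b$, the ASEP started with all particles on the left has a particle to the left of $N-k-cN$ or an empty site to the right of $N-k+cN$.*

**Theorem B** ([LL20, Theorems 1, 2], and [Lac16] for $b=0$). *Let $b\to0$ and $k\le N/2$.*

1. *If $bN/\max(1,\log k)\to\infty$ and $k/N\to\alpha$, then $T^{N,k}_{\rm mix}(\varepsilon)\sim\tau(\alpha)N/b$.*
2. *If $k\to\infty$ and $bN/\log k\to0$, then $T^{N,k}_{\rm mix}(\varepsilon)\sim(\log k)/(2\gamma)$.*

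Several ideas below also come from earlier work.

- The Hopf–Cole transform is due to Gärtner [Gär88] and was applied to mixing in [LL19, LP16]. In the form (3.1) it is the one-particle case of Schütz's duality [Sch97].
- The lower bound is a variant of Wilson's second moment method [Wil04].
- The coupling of Section 6, and the use of the fluctuations of an area to force coalescence, follow [LL20]. We replace their multiscale analysis by one Lyapunov function.
- The use of censoring [PW13] to reduce the shuffle to a coarse skeleton is due to Lacoin [Lac16]. We need a quantitative version, with a growing number of blocks and a very inhomogeneous equilibrium. Lemmas 9 and 10 provide it.
- The Hecke algebra structure of the shuffle goes back to [DR00] and is central in [BN22, Zha24].

### 2.4 Organization of the paper

Section 3 collects tools. Section 4 states three non-asymptotic estimates and deduces the theorems from them. The estimates are proved in Sections 5, 6 and 7, which are independent of each other.

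## 3. Technical preliminaries

### 3.1 Notation

We write $\mu$ for $\mu_N$ or $\mu_{N,k}$. Unless stated otherwise, $c$ and $C$ are positive absolute constants that may change from line to line. For $p<1$ set
$$[n]=1+\lambda+\dots+\lambda^{n-1},\qquad\varrho=1-2\sqrt{pq},\qquad\Lambda=4+N\log\lambda,\qquad\theta=\Lambda/N.$$
When $\lambda\le2$ and $N\ge16$, we have $\theta\le1$ and $c\theta^2\le\gamma\le C\theta^2$.

### 3.2 Height functions and monotonicity

For $\sigma\in\mathcal S_N$ and $x,y\in[\![0,N]\!]$, let
$$H(x,y)=\#\{i\le x:\sigma(i)>y\},\qquad m(x,y)=H(x,y)-(x-y)_+.$$
For the ASEP we always put $y=N-k$, and write $H(x)$, $m(x)$ and
$$\omega(x)=\lambda^{|x-y|/2}.$$
Thus $m(x)$ counts the particles in $[\![1,x]\!]$ if $x\le y$, and the empty sites in $[\![x+1,N]\!]$ if $x\ge y$. We call $x$ a *corner* of $\eta$ if $\eta(x)\ne\eta(x+1)$.

Configurations are ordered by pointwise comparison of $H$. The largest permutation is $\sigma_{\max}:i\mapsto N+1-i$, and the smallest is the identity. Their projections are denoted by $\wedge$ and $\vee$.

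The maps $\sigma\mapsto\sigma^{i,\pm}$ are increasing [LL19, Appendix A], and $\sigma^{i,+}\le\sigma^{i,-}$. Using common clocks and common uniform variables therefore gives a coupling which is increasing in the initial condition and decreasing in $p$. This remains true if the updates at some sites are suppressed.

### 3.3 The Hopf–Cole transform

Let $p<1$ and $k\in[\![1,N-1]\!]$. Let $\eta^{(1)}<\dots<\eta^{(k)}$ be the particle positions, and let $L=\mathcal L_{N,1}$ be the generator of a single particle. For $g:[\![1,N]\!]\to\mathbb R$,
$$F_g(\eta):=\sum_{i=1}^k\lambda^{i-1}g(\eta^{(i)})\quad\text{satisfies}\quad\mathcal L_{N,k}F_g=F_{Lg}.\tag{3.1}$$
Indeed, when particles $i$ and $i+1$ sit at $x$ and $x+1$, the two forbidden jumps would contribute $(p\lambda^{i-1}-q\lambda^i)(g(x+1)-g(x))=0$.

Taking $g=\mathbf 1_{[\![1,x]\!]}$, we find that $Y(x):=\lambda^{(y-x)/2}[H(x)]$ satisfies
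$$\mathcal L_{N,k}Y(x)=\sqrt{pq}\,\big(Y(x-1)+Y(x+1)\big)-Y(x),\qquad x\in[\![1,N-1]\!].$$
Let $\Delta$ be the discrete Laplacian on $[\![1,N-1]\!]$ with zero boundary values. Put $\mathcal A=\sqrt{pq}\,\Delta-\varrho$ and $\mathsf p_t=e^{t\mathcal A}$. The matrix $\mathsf p_t$ is symmetric and positive definite, with nonnegative entries. Its largest eigenvalue is $e^{-\gamma t}$, with eigenvector $\sin(\pi x/N)$.

Consider two copies $\eta_t\ge\eta'_t$, and let $D_t=Y(\eta_t,\cdot)-Y(\eta'_t,\cdot)$. It vanishes at $0$ and $N$, so $\mathbb ED_t=\mathsf p_t\,\mathbb ED_0$. Since $H(x)\ge(x-y)_+$,
$$\text{raising }H(x)\text{ by one raises }Y(x)\text{ by at least }\omega(x)\ge1.\tag{3.2}$$
For deterministic initial conditions, Markov's inequality and the $\ell^2$ bound on $\mathsf p_t$ give
$$\mathbb P(\eta_t\ne\eta'_t)\le Ne^{-\gamma t}\max_xD_0(x).\tag{3.3}$$

Write $V(t,x)=\mathbb ED_t(x)$ for the pair started from $(\wedge,\vee)$. Bounding each term of a geometric sum by the largest gives the first inequality below. Comparison with the principal eigenvector gives the second:
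$$V(0,x)\le\min(x,N-x,k)\,\lambda^{(N-|x-k|)/2},\qquad V(t,x)\le N\lambda^{N/2}e^{-\gamma t}.\tag{3.4}$$
By (3.2) and monotonicity,
$$\mathbb E\,m(\eta^\wedge_t,x)-\mu(m(x))\le V(t,x)/\omega(x).\tag{3.5}$$
A permutation is determined by its projections, so summing (3.3) over $k$ yields
$$d^N(t)\le N^3\lambda^{N/2}e^{-\gamma t}.\tag{3.6}$$

### 3.4 The equilibrium measure

The first assertion below is known; see [BP15].

**Lemma 1.** *For $p<1$ the following hold.*

1. *Each of $\pm(\sigma(x)-x)$ and $\pm(\sigma^{-1}(x)-x)$ is at least $r\ge0$ with $\mu$-probability at most $\lambda^{-r}$.*
2. *$\operatorname{Var}_\mu H(x,y)\le\mu(m(x,y))\le(N-y)\lambda^{-|x-y|}$.*
3. *$\mu(\sigma(x)=y)\ge cN^{-1}\lambda^{-|x-y|}$ for $x,y\in[\![1,N]\!]$.*

*Proof.* The numbers $n_x=\#\{i>x:\sigma(i)<\sigma(x)\}$ encode $\sigma$ bijectively and add up to $\mathrm{inv}(\sigma)$. Under $\mu$ they are therefore independent truncated geometric variables, and $\mu(n_x\ge r)\le\lambda^{-r}$. Also $\sigma(x)\le x+n_x$. As $\mu$ is invariant under inversion and under conjugation by $\sigma_{\max}$, this proves (1).

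The variable $m(x,y)$ equals $\#\{j>y:\sigma^{-1}(j)\le x\}$ if $x\le y$, and $\#\{i>x:\sigma(i)\le y\}$ if $x\ge y$. So (1) gives the bound on its mean. The measure $\mu_{N,k}$ is the law of independent Bernoulli variables conditioned on their sum, and such variables are negatively associated [JP83]. This gives the bound on the variance.

Exchanging two adjacent cards changes $\mu(\sigma)$ by a factor at most $\lambda$. Hence $\mu(\sigma(x)=y)\ge\lambda^{-|x-x'|}\mu(\sigma(x')=y)$ for all $x'$. By (1), some $x'$ with $\lambda^{|x'-y|}\le e^2$ satisfies $\mu(\sigma(x')=y)\ge1/(2N)$. This proves (3). ∎

For $\kappa\in(0,1]$, let $\mathcal G_\kappa$ be the set of $\eta$ such that every interval $I\subset[\![1,N-1]\!]$ containing no corner of $\eta$ satisfies $|I|\le\kappa^{-1}\min_I\omega^2$.

**Lemma 2.** *If $\lambda\le2$ and $k\le N/2$, then $\mu(\mathcal G_\kappa^c)\le3k\exp\big(-ck/(N\kappa\Lambda^2)\big)$.*

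*Proof.* Sum Lemma 1(3) over the $\lceil k/\Lambda\rceil$ labels on either side of $y+\frac12$. This shows that both $\mu(\eta(x)=1)$ and $\mu(\eta(x)=0)$ are at least
$$\nu(x):=ck/(N\Lambda\,\omega(x)^2).$$
By negative association, $\eta$ is constant on an interval $I$ with probability at most $2e^{-\nu(I)}$.

Suppose that $|I|>\kappa^{-1}\omega(x)^2$ for some $x\in I$. At least $|I|/\Lambda$ sites of $I$ lie within distance $|I|/\Lambda$ of $x$, and $\omega^2\le e\,\omega(x)^2$ at these sites. Thus $\nu(I)\ge6h$, where $h=c'k/(N\kappa\Lambda^2)$ and $c'>0$ is absolute.

We may assume $h\ge1$, since otherwise $3ke^{-h}\ge1$. Cut $[\![1,N-1]\!]$ into intervals of $\nu$-mass in $[h,2h]$, and a remainder of mass less than $h$. There are at most $k$ such pieces, because $\sum\nu\le k$. The interval $I$ contains one of them, and a union bound concludes. ∎

## 4. From three estimates to the mixing times

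### 4.1 The estimates

In the next three propositions we assume $\lambda\le2$, $N\ge16$ and $k\le N/2$.

**Proposition 3.** *Let $z\in[\![k,y]\!]$ satisfy $k\lambda^{z-y}\ge1$, and set*
$$B=\frac{\sqrt k\,\lambda^{N/2}}N\sum_{x=z}^{N-1}\ \sum_{k\le x'\le3N/4}e^{-\theta(x-z)}\,\mathsf p_t(x,x')\,e^{-\theta(x'-k)}.$$
*Then for all $t>0$,*
$$1-d^{N,k}(t)\le C(1+\gamma t)\big(\Lambda^3B^{-2}+B^{-1}+\theta\big).$$

**Proposition 4.** *For all $I\subset[\![1,N-1]\!]$, $\kappa\in(0,1]$, $t\ge0$ and $s>0$,*
$$d^{N,k}(t+s)\le2\,\mathbb P\big(\exists x\notin I:\ m(\eta^\wedge_t,x)>0\big)+2\mu(\mathcal G_\kappa^c)+C\Big(\frac{\sqrt{N/\kappa}}s\sum_{x\in I}V(t,x)\Big)^{2/3}.$$

**Proposition 5.** *For every integer $K\in[\Lambda,N]$ and all $t\ge0$,*
$$d^N\big(t+16(N/K)^2\log N\big)\le CK^3\big(\sqrt N\,\lambda^{N/2}e^{-\gamma t}\big)^{1/2}+C/N.$$

### 4.2 The ASEP in the crossover regime

Assume that $k\to\infty$, $k/N\to\alpha$ and $bN/\log k\to\beta\in(0,\infty)$. In this subsection constants may depend on $\alpha$, $\beta$ and the parameter $\delta$ below. We have $\log\lambda\sim2b$, $\varrho\sim b^2/2$ and $\Lambda=O(\log k)$. Put
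$$a_1=bN+\tfrac12\log k,\qquad a_2=\big(b(N-2k)-\tfrac12\log k\big)_+,\qquad\Psi(t)=a_1-\frac{b^2t}2-\frac{a_2^2}{2b^2t}.$$
The largest zero of $\Psi$ is
$$t_*=b^{-2}\Big(a_1+\sqrt{a_1^2-a_2^2}\Big)\sim t_{N,k},$$
which is of order $N^2/\log k$. The ratios $a_1/\log k$ and $a_2/\log k$ have distinct finite limits. So for each small $\delta>0$ and all large $N$,
$$\Psi((1+\delta)t_*)\le-c\log k,\qquad\Psi((1-\delta)t_*)\ge c\log k.\tag{4.1}$$

Define
$$z=\max\big(k,\lceil y-\log k/\log\lambda\rceil\big),\qquad\ell=z-k,\qquad v=k\lambda^{z-y}.$$
Then $k\le z\le y$ and $v\ge1$. If $\ell>0$, then $v\le\lambda$. Moreover $z\le(1-c)N$ and $b\ell=a_2+o(\log k)$. For $t$ of order $t_*$, it follows that
$$\sqrt k\,\lambda^{N/2}\exp\Big(-\frac{b^2t}2-\frac{\ell^2}{2t}\Big)=e^{\Psi(t)+o(\log k)}.\tag{4.2}$$

**Upper bound.** Let $t=(1+\delta)t_*$ and $\vartheta=\ell/t$. Since $t\ge N/b$, we have $\vartheta\le b\le\frac12\log\lambda$.

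Put $u(x)=e^{-\vartheta(x-k)}$. Then (3.4) gives $V(0,\cdot)\le k\lambda^{N/2}u$. Also $\mathcal Au\le(2\sqrt{pq}\cosh\vartheta-1)u$, and this coefficient equals $\frac12(\vartheta^2-b^2)+o(b^2)$. By (4.2),
$$V(t,x)\le\sqrt k\,e^{\Psi(t)+o(\log k)}e^{-\vartheta(x-z)}.$$
The last factor exceeds one only if $\ell>0$ and $x<z$. In that case $\sqrt k\,e^{\vartheta(z-x)}\le\sqrt v\,\omega(x)\le2\omega(x)$. So by (4.1) there is $\varepsilon\in(0,1)$ such that, for large $N$ and all $x$,
$$V(t,x)\le k^{-4\varepsilon}\max(\sqrt k,\omega(x)).\tag{4.3}$$

Apply Proposition 4 with
$$I=\{x\in[\![1,N-1]\!]:\omega(x)\le k^{1/2+\varepsilon}\},\qquad\kappa=k^{1-\varepsilon}/N,\qquad s=N^2k^{-\varepsilon}=o(t_*).$$
The set $I$ is an interval containing $y$. The function $m$ is nondecreasing on $[\![0,y]\!]$ and nonincreasing on $[\![y,N]\!]$. To control the first term it therefore suffices to consider the at most two sites $x\in[\![1,N-1]\!]\setminus I$ adjacent to $I$. At such a site, (3.5), (4.3) and Lemma 1(2) give
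$$\mathbb E\,m(\eta_t^\wedge,x)\le k^{-2\varepsilon}+k^{-4\varepsilon}\to0.$$
The second term tends to zero by Lemma 2. Finally $\sum_IV(t,\cdot)\le Nk^{1/2-3\varepsilon}$, so the third term is at most $Ck^{-\varepsilon}$. Hence $d^{N,k}(t+s)\to0$.

**Lower bound.** Let $t=(1-\delta)t_*$. Let $X$ be the walk on $\mathbb Z$ that jumps in each direction at rate $\sqrt{pq}$. Then $e^{\varrho t}\mathsf p_t$ is the kernel of $X$ killed outside $[\![1,N-1]\!]$.

Fix a small $\varepsilon>0$, start $X$ at $x\in[\![z+2\varepsilon N,z+3\varepsilon N]\!]$, and consider
$$\mathcal T=\{\,|X_u-x+\ell u/t|\le\varepsilon N\text{ for all }u\le t\,\}.$$
On $\mathcal T$ the walk is not killed, and it ends in $[\![k,k+4\varepsilon N]\!]\subset[\![k,3N/4]\!]$.

Choose $\vartheta\ge0$ with $2\sqrt{pq}\sinh\vartheta=\ell/t$, so that $\vartheta=(1+o(1))\ell/t=O(\log k/N)$. Tilt the law of $X$ by the density
$$\exp\big(-\vartheta(X_t-x)-2\sqrt{pq}\,t(\cosh\vartheta-1)\big).$$
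The tilted walk has drift $-\ell/t$, and its variance at time $t$ is $O(t)=o(N^2)$. By Doob's inequality it realizes $\mathcal T$ with probability tending to one. Undoing the tilt, we get
$$\mathbb P(\mathcal T)\ge\exp\big(-\ell^2/(2t)-C\varepsilon\log k\big).$$
For these starting and ending points, the two exponential weights in $B$ have product at least $e^{-7\varepsilon\Lambda}$. Summing over $x$ and using (4.2) gives
$$B\ge\exp\big(\Psi(t)-C\varepsilon\log k-o(\log k)\big).$$
By (4.1), $B\ge k^c$ if $\varepsilon$ is small enough. As $\gamma t$ and $\Lambda$ are $O(\log k)$, and $\theta\le\Lambda/k$, Proposition 3 yields $d^{N,k}(t)\to1$.

Since $\delta$ is arbitrarily small, the mixing time is asymptotic to $t_{N,k}$ in this regime.

### 4.3 Biases bounded away from zero

Theorem A concerns a fixed $p$. The next lemma allows $p$ to vary.

**Lemma 6.** *If $p_N\to p_\infty>1/2$ and $k/N\to\alpha\le1/2$, then $T^N_{\rm mix}(\varepsilon)\sim2N/b$ and $T^{N,k}_{\rm mix}(\varepsilon)\sim\tau(\alpha)N/b$.*

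*Proof.* Let $\mathcal B$ be the set of configurations with $m(x,y)=0$ whenever $|x-y|\ge\sqrt N$. Here $y=N-k$ for the ASEP, and $y$ is arbitrary for the shuffle. This set is decreasing. By Lemma 1(2), $\mu(\mathcal B)\to1$ whenever the bias stays away from zero.

For the lower bound, fix $p''$ close to $p_\infty$ with $p_N\le p''$ for large $N$. The ASEP from $\wedge$ with parameter $p_N$ dominates the one with parameter $p''$. By Theorem A it is outside $\mathcal B$, with probability tending to one, at time $(1-\delta)\tau(\alpha)N/(2p''-1)$. This proves the lower bound for the ASEP. Taking $k=\lfloor N/2\rfloor$ gives it for the shuffle.

For the upper bound, pass to a subsequence along which either $q_N\le N^{-3}$ or $q_N>N^{-3}$. In the first case, with probability tending to one, the chain agrees up to time $O(N)$ with the chain for $p=1$. Also $\mu_N(\mathrm{id})\to1$ by Lemma 1(1). So Theorem A applies.

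In the second case $\lambda\le N^3$. Fix $p'\in(1/2,p_\infty)$, and let $t$ be $1+\delta$ times the asymptotic mixing time for $p'$. By Theorem A and domination, the chain with parameter $p_N$ started from the top lies in $\mathcal B$ at time $t$ with probability tending to one.

On $\mathcal B$ we have $m\le2\sqrt N$, so each $Y(x)$ exceeds its minimal value by at most $N\lambda^{3\sqrt N}$. Apply (3.3) to each relevant projection. Conditionally on this event, the probability that not all initial conditions have merged by time $t+\delta N$ is at most $N^3\lambda^{3\sqrt N}e^{-\gamma\delta N}$, which tends to zero. Now let $\delta\to0$ and $p'\to p_\infty$. ∎

### 4.4 The ASEP: proof of Theorem 2

Suppose that $k+bN\to\infty$. Passing to subsequences, we may assume that $b$, $k/N$ and $bN/\log k$ converge. Call the last limit $\beta\in[0,\infty]$, with $\beta=\infty$ if $k=1$.

- If $\beta=\infty$, then $bN\to\infty$ and $t_{N,k}\sim\tau(\alpha)N/b$. We use Theorem B(1) if $b\to0$, and Lemma 6 otherwise.
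- If $0<\beta<\infty$, then $k\to\infty$ and Section 4.2 applies.
- If $\beta=0$, then $k\to\infty$ and $t_{N,k}\sim(\log k)/(2\gamma)$. We use Theorem B(2).

Conversely, suppose that $k$ and $bN$ are bounded along a subsequence. Apply Proposition 4 with $t=0$, $I=[\![1,N-1]\!]$ and $\kappa=1/N$. The first two terms vanish, and $\sum_xV(0,x)=O(N)$ by (3.4). Hence $T^{N,k}_{\rm mix}(1/4)=O(N^2)$.

On the other hand, $\gamma=O(N^{-2})$, and reversibility gives the standard bound $d^{N,k}(t)\ge\frac12e^{-\gamma t}$. The ratio $T^{N,k}_{\rm mix}(\varepsilon)/T^{N,k}_{\rm mix}(1/4)$ is therefore at least a fixed multiple of $\log(1/(2\varepsilon))$. This excludes cutoff. ∎

### 4.5 The card shuffling: proof of Theorem 1

Assume first that $b=o(N^{-1/2})$. Put $J=bN+\log N$, so that $J\to\infty$, $J^2=o(N)$ and $\Lambda\le CJ$.

For the upper bound in (2.2), apply Proposition 5 with
$$K=\lceil\Lambda\log N\rceil\le CJ^2,\qquad\gamma t=\tfrac12\log(N\lambda^N)+13\log J.$$
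Its right side is $O(J^{-1/2}+N^{-1})$. The additional time $16(N/K)^2\log N$ is $O(1/(\gamma\log N))$.

For the lower bound, apply Proposition 3 with $k=z=\lfloor N/2\rfloor$ and $\gamma t=\frac12\log(N\lambda^N)-5\log J$. Let $I=[\![k,k+1/\theta]\!]\subset[\![k,3N/4]\!]$. Keeping only the principal mode of the positive definite matrix $\mathsf p_t$, we get
$$\sum_{x,x'\in I}\mathsf p_t(x,x')\ge e^{-\gamma t}\,\frac2N\Big(\sum_{x\in I}\sin\frac{\pi x}N\Big)^2\ge\frac{cN}{\Lambda^2}e^{-\gamma t}.$$
Hence $B\ge c\Lambda^{-2}\sqrt N\lambda^{N/2}e^{-\gamma t}\ge cJ^3$. It follows that $1-d^N(t)\le CJ(J^{-3}+J/N)\to0$.

This proves (2.2). Since $\frac12\log(N\lambda^N)\sim bN+\frac12\log N$, it also proves (2.1) in this range.

By a subsequence argument, it remains to prove (2.1) when $b\sqrt N$ stays away from zero and $b$ converges. The right side of (2.1) is then asymptotic to $2N/b$. If $b\to0$, the upper bound follows from (3.6), and the lower bound from Theorem B(1) with $k=\lfloor N/2\rfloor$. Otherwise Lemma 6 applies. ∎

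## 5. A distinguishing statistic: proof of Proposition 3

We use the statistic $F_g$ of (3.1), with $g(x)=e^{-\theta(x-z)_+}$. Put
$$v=k\lambda^{z-y}\in[1,k],\qquad\bar M=\mu(F_g),\qquad M=\mathbb EF_g(\eta_t^\wedge),\qquad E=M-\bar M.$$

### 5.1 Means

Keeping the $\lceil n/\Lambda\rceil$ largest terms of $[n]$ shows that
$$c\,n\lambda^n/\Lambda\le[n]\le n\lambda^n,\qquad1\le n\le N.\tag{5.1}$$
Running the semigroup in (3.1) to infinite time gives $\mu(F_h)=[k]\,\mu_{N,1}(h)$ for every $h$, where $\mu_{N,1}(x)=\lambda^{x-1}/[N]$. Since $g(x)\le\lambda^{z-x}$ for all $x$,
$$\bar M\le N\lambda^z[k]/[N]\le C\Lambda v.\tag{5.2}$$

Let $W(t,x)=\mathbb EY(\eta^\wedge_t,x)-\mu(Y(x))$. Then $W(t,\cdot)=\mathsf p_tW(0,\cdot)$ and $W(0,\cdot)\ge0$. For $k\le x\le3N/4$, we use $[x]/[N]\le x/N$ and (5.1) to obtain
$$W(0,x)=\lambda^{(y-x)/2}[k]\Big(1-\frac{[x]}{[N]}\Big)\ge\frac{ck}\Lambda\,\lambda^{N/2}e^{-\theta(x-k)}.$$
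Summation by parts now gives
$$E=\sum_{x=z}^{N-1}\big(g(x)-g(x+1)\big)\lambda^{(x-y)/2}W(t,x)\ge\frac\theta2\sqrt{\frac vk}\sum_{x=z}^{N-1}e^{-\theta(x-z)}W(t,x)\ge c\sqrt v\,B.\tag{5.3}$$

### 5.2 Variances

Let $\mathcal K$ be the class of functions $h:[\![1,N]\!]\to(0,1]$ with $h(x+1)\le h(x)\le e^\theta h(x+1)$. It contains $g$. It is stable under $e^{sL}$, because two walks started at neighboring sites and driven by the same jump attempts stay ordered and at distance at most one.

Let $\Gamma F(\eta)$ be the sum, over all transitions from $\eta$, of the rate times the squared increment of $F$. For $h\in\mathcal K$, a jump of particle $i$ changes $F_h$ by at most $2\theta\lambda^{i-1}h(\eta^{(i)})$. Since $h$ is nonincreasing and at most one,
$$\lambda^{i-1}h(\eta^{(i)})=\big(1+(\lambda-1)[i-1]\big)h(\eta^{(i)})\le1+2\theta F_h(\eta).$$
Each particle jumps at rate at most one, so
$$\Gamma F_h\le4\theta^2F_h+8\theta^3F_h^2.\tag{5.4}$$

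We may assume $8\theta^3(t+\gamma^{-1})\le1$, since otherwise the proposition is trivial. By (3.1), $s\mapsto F_{e^{(t-s)L}g}(\eta_s^\wedge)$ is a martingale on $[0,t]$ with mean $M$. By (5.4), its variance $w(s)$ satisfies
$$w'\le4\theta^2M+8\theta^3(M^2+w),\qquad w(0)=0.$$
Gronwall's lemma gives $\operatorname{Var}F_g(\eta^\wedge_t)\le C\theta^2t(M+\theta M^2)$.

Similarly, the Poincaré inequality $2\gamma\operatorname{Var}_\mu F_g\le\mu(\Gamma F_g)$ and (5.4) give
$$\operatorname{Var}_\mu F_g\le C\theta^2\gamma^{-1}(\bar M+\theta\bar M^2).$$
By (5.2) and $v\le N$, we have $\bar M+\theta\bar M^2\le C\Lambda^3v$. Both variances are therefore at most $C(1+\gamma t)(\Lambda^3v+E+\theta E^2)$.

Apply Chebyshev's inequality to the event $\{F_g>\bar M+E/2\}$ under the two laws. Together with (5.3) and $v\ge1$, this proves the proposition. ∎

## 6. Coalescence of interfaces: proof of Proposition 4

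### 6.1 The coupling

Attach to each pair $(x,n)$ two independent Poisson clocks, of rates $p$ and $q$. When the first rings, every copy with $H(x)=n$ and $(\eta(x),\eta(x+1))=(1,0)$ moves its particle to the right. The second clock acts in the same way for the pattern $(0,1)$ and a move to the left.

This coupling preserves the order. Indeed, suppose that two ordered copies have the same height at $x$. If the upper one has the pattern $(1,0)$, then so does the lower one. If the lower one has the pattern $(0,1)$, then so does the upper one. Copies with different heights at $x$ never jump across $(x,x+1)$ at the same time.

Let $\eta^\mu$ be a stationary copy, and let $(\eta^+,\eta^-)$ be either $(\eta^\wedge,\eta^\mu)$ or $(\eta^\mu,\eta^\vee)$. By monotonicity, $d^{N,k}(t+s)$ is at most the sum over these two pairs of $\mathbb P(\eta^+_{t+s}\ne\eta^-_{t+s})$.

Fix one pair and put
$$D=Y(\eta^+,\cdot)-Y(\eta^-,\cdot),\qquad A=\sum_xD(x).$$
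Each transition changes at most one coordinate of $D$, and the drift of $D$ is $\mathcal AD$. Since $\sum_x\mathcal AD(x)\le0$, the area $A$ is a nonnegative supermartingale. It is absorbed at zero.

### 6.2 A Lyapunov function

Let $G=(-\Delta)^{-1}$. Its entries are $G(x,x')=x(N-x')/N\in[0,N/4]$ for $x\le x'$. On the nonnegative orthant define
$$U(D)=A^2+\frac1{2N}\langle D,GD\rangle,\qquad\Phi=U^{1/4}.$$
The noise makes $\Phi$ decrease when $D$ is spread out, and the Laplacian makes it decrease when $D$ is concentrated. The next lemma combines these two effects.

**Lemma 7.** *The drift of $\Phi(D)$ is always nonpositive. If $A>0$ and $\eta^\mu\in\mathcal G_\kappa$, it is at most $-c\sqrt{\kappa/N}\,A^{-1/2}$.*

*Proof.* Assume $A>0$. We have $A^2\le U\le\frac98A^2$, $\partial_xU\ge2A$ and $\partial_x^2U\le\frac94$. Therefore
$$\partial_x^2\Phi=\frac{4U\partial_x^2U-3(\partial_xU)^2}{16\,U^{7/4}}\le\frac{(\frac{81}8-12)A^2}{16\,U^{7/4}}\le-cA^{-3/2}.\tag{6.1}$$
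Moreover,
$$\langle\nabla U,\Delta D\rangle=2A\sum_x\Delta D(x)-\frac{\|D\|_2^2}N\le-\frac{\|D\|_2^2}N.$$
Expand each jump of $\Phi$ to first order. The first-order terms contribute
$$\langle\nabla\Phi,\mathcal AD\rangle\le-cA^{-3/2}\|D\|_2^2/N.$$
By (6.1), all the remainders are nonpositive.

Let $S=\{x:D(x)>0\}$, and let $\mathcal C$ be the set of $x\in S$ that are corners of $\eta^+$ or of $\eta^-$. At $x\in\mathcal C$, one copy jumps alone at rate at least $q\ge1/3$. By (3.2), this changes $D(x)$ by some $\delta$ with $|\delta|\ge\omega(x)$, and we also have $\omega(x)\le D(x)\le A$. The corresponding remainder is at most
$$-c\int_0^{|\delta|}(|\delta|-u)(A+u)^{-3/2}\,du\le-c\,\omega(x)^2A^{-3/2}.$$
This remains valid, by continuity, if the jump ends at $D=0$. With $Q=\sum_{x\in\mathcal C}\omega(x)^2$, the drift is thus at most
$$-cA^{-3/2}\big(Q+\|D\|_2^2/N\big).\tag{6.2}$$

Now assume $\eta^\mu\in\mathcal G_\kappa$. Every maximal interval $[\![u,u']\!]$ of $S$ meets $\mathcal C$, because $\eta^+(u)=1$ and $\eta^+(u'+1)=0$. So each maximal interval of $S\setminus\mathcal C$ is adjacent to some $x\in\mathcal C$. It contains no corner of $\eta^\mu$, hence has at most $\lambda\omega(x)^2/\kappa$ sites. This gives $|S|\le5Q/\kappa$. By Cauchy–Schwarz,
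$$A^2\le|S|\,\|D\|_2^2\le5\kappa^{-1}Q\,\|D\|_2^2.$$
The arithmetic–geometric mean inequality then gives $Q+\|D\|_2^2/N\ge c\sqrt{\kappa/N}\,A$. Insert this in (6.2). ∎

### 6.3 Conclusion

Let $\mathcal E$ be the event that $m(\eta_t^\wedge,x)=0$ for all $x\notin I$, and let $\Sigma=\sum_{x\in I}V(t,x)$. On $\mathcal E$, the function $D_t$ vanishes outside $I$. Hence $\mathbb E[\mathbf 1_{\mathcal E}A_t]\le\Sigma$ and $\mathbb E[\mathbf 1_{\mathcal E}\Phi(D_t)]\le C\sqrt\Sigma$.

For $R>0$, the maximal inequality gives $\mathbb P(\mathcal E,\ \sup_{u\ge t}A_u>R)\le\Sigma/R$. Dynkin's formula and Lemma 7 give
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\int_t^{t+s}\mathbf 1_{\{0<A_u\le R,\ \eta^\mu_u\in\mathcal G_\kappa\}}\,du\Big]\le C\sqrt{NR\Sigma/\kappa}.$$
By stationarity, $\eta^\mu$ spends an expected time $s\,\mu(\mathcal G_\kappa^c)$ outside $\mathcal G_\kappa$ during $[t,t+s]$. If $A_{t+s}>0$, then $A$ is positive on this whole interval. Writing $h=s^{-1}\sqrt{N/\kappa}$, we obtain
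$$\mathbb P(A_{t+s}>0)\le\mathbb P(\mathcal E^c)+\mu(\mathcal G_\kappa^c)+\Sigma/R+Ch\sqrt{R\Sigma}.$$
Optimize over $R$ and sum over the two pairs. ∎

## 7. Mixing the deck through its skeleton: proof of Proposition 5

Let $P_t=e^{t\mathcal L_N}$. By reversibility, $P_t$ also describes the evolution of densities with respect to $\mu$. Let $\tau_i$ be the transposition $(i,i+1)$.

### 7.1 The worst initial condition

Define a Markov kernel $R_i$ as follows. It sends $\sigma$ to $\sigma\tau_i$ with probability $1$ if $\sigma(i)>\sigma(i+1)$, and with probability $1/\lambda$ otherwise. With the remaining probability it leaves $\sigma$ unchanged. Then $\mathcal L_N=p\sum_i(R_i-\mathrm{Id})$.

Define $R'_j$ in the same way on labels. It sends $\sigma$ to $\tau_j\sigma$ with probability $1$ if the card $j+1$ precedes the card $j$, and with probability $1/\lambda$ otherwise. Both kernels are reversible for $\mu$.

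The kernels $R_i$ and $R'_j$ commute. If $\{\sigma(i),\sigma(i+1)\}=\{j,j+1\}$, they preserve the set $\{\sigma,\sigma\tau_i\}$ and coincide on it. Otherwise, neither exchange affects the comparison on which the other depends. This is the commutation of right and left multiplication in the Hecke algebra.

**Lemma 8.** *For every $t$, the maximum defining $d^N(t)$ is attained at $\sigma_{\max}$.*

*Proof.* If $\xi\ne\sigma_{\max}$, some card $j$ precedes the card $j+1$ in $\xi$. Then $\xi'=\tau_j\xi$ has one more inversion, and $\delta_\xi=\delta_{\xi'}R'_j$. Hence
$$\delta_\xi P_t-\mu=(\delta_{\xi'}P_t-\mu)R'_j.$$
Markov kernels contract total variation, so $\xi'$ is at least as far from equilibrium at time $t$ as $\xi$. Iterate. ∎

### 7.2 Reduction to the skeleton

Cut the positions at $x_i=\lfloor iN/K\rfloor$ and the labels at $y_j=N-x_{K-j}$, for $0\le i,j\le K$. Each block has a size $n\in[N/(2K),2N/K]$, and $\lambda^n\le e^2$ because $K\ge\Lambda$.

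The *skeleton* of $\sigma$ is the family $X_{ij}=H(x_i,y_j)$, $1\le i,j\le K-1$. It carries the same information as the table $(n_{ij})$, where $n_{ij}$ counts the cards in position block $i$ whose label is in label block $j$.

Let $\tilde P_s$ be the semigroup with no updates at $x_1,\dots,x_{K-1}$, and let $\Pi=\lim_{s\to\infty}\tilde P_s$. Thus $\Pi$ equilibrates each position block. Take $s=8(N/K)^2\log N$. A block of size $n\ge2$ has gap $\gamma_n\ge1-\cos(\pi/n)\ge2/n^2$. Applying (3.6) in each block gives
$$\max_\xi\|\tilde P_s(\xi,\cdot)-\Pi(\xi,\cdot)\|_{TV}\le eN^3e^{-sK^2/(2N^2)}=e/N.\tag{7.1}$$

We recall the censoring argument of [PW13, Lac16]. The update $\Theta_ih(\sigma)=ph(\sigma^{i,+})+qh(\sigma^{i,-})$ is the conditional expectation given the pair $\{\sigma,\sigma\tau_i\}$. It is self-adjoint and preserves increasing functions. The two elements of the pair are comparable, so $\mu(g\,\Theta_ih)\le\mu(gh)$ for increasing $g$ and $h$.

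Let $\psi$ be the density of $\delta_{\sigma_{\max}}$, which is increasing. For increasing $g$, deleting one update from $\mu(g\,\Theta_{i_n}\cdots\Theta_{i_1}\psi)$ can only increase it: move the later updates onto $g$ and use the last inequality. Averaging over the update sequence gives
$$\mu(g\,P_{t+2s}\psi)\le\mu(g\,\tilde P_sP_t\tilde P_s\psi).$$
Choose the increasing function $g=\mathbf 1_{\{P_{t+2s}\psi>1\}}$. With Lemma 8 and (7.1), this yields
$$d^N(t+2s)\le\mu\big((1-f)_+\big)+2e/N,\qquad\text{where }f:=\Pi P_t\Pi\psi.\tag{7.2}$$

The density $f$ is increasing. We claim that it depends only on the skeleton. It is invariant under permutations within position blocks. The function $\Pi\psi$ is proportional to the indicator that, for every $i$, position block $i$ carries label block $K+1-i$. It is therefore invariant under $\sigma\mapsto\tau_j\sigma$ whenever $j$ and $j+1$ lie in one label block. This invariance is equivalent to being fixed by $R'_j$, which commutes with $P_t$ and $\Pi$. So $f$ is also invariant under permutations within label blocks, and the claim follows.

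Put $v_{ij}=N\lambda^{-|x_i-y_j|}$. Since $\Pi X_{ij}=X_{ij}$, monotonicity shows that $\mu(fX_{ij})$ is at most the mean of $X_{ij}$ at time $t$ started from $\sigma_{\max}$. By (3.4) and (3.5),
$$\operatorname{Cov}_\mu(f,X_{ij})\le\sqrt{v_{ij}}\,\sqrt N\,\lambda^{N/2}e^{-\gamma t}.\tag{7.3}$$

### 7.3 From covariances to total variation

Let $\alpha_{ij}$ be the maximum of $\mu(X_{ij}=Z)$ over all functions $Z$ of the other skeleton coordinates.

**Lemma 9.** *If $f$ is an increasing probability density that depends only on the skeleton, then all the covariances below are nonnegative and*
$$\mu\big((1-f)_+\big)\le4\sum_{i,j}\sqrt{\alpha_{ij}\operatorname{Cov}_\mu(f,X_{ij})}.$$

*Proof.* List the coordinates as $X_1,X_2,\dots$, by increasing $j$ and, for each $j$, by increasing $i$. Let $\mathcal F_r$ be generated by the first $r$ of them. We first prove the following property.

> (M) If $g$ is increasing, then on each atom of $\mathcal F_{r-1}$, the conditional expectation $\mu(g\mid\mathcal F_r)$ is a nondecreasing function of $X_r$.

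Say that $X_r=X_{ij}$. Encode $\sigma$ by three pieces of data:

- the position of each card with label at most $y_{j-1}$;
- the word $\zeta$ obtained by deleting these cards, and writing $1$ for a label above $y_j$ and $0$ otherwise;
- the relative orders of the cards within each of these two remaining groups.

The inversion number is a sum of contributions of the three pieces. They are therefore independent under $\mu$, and $\zeta$ has law $\mu_{N-y_{j-1},N-y_j}$.

With the other data fixed, $\sigma$ is increasing in $\zeta$. Indeed, two ordered words are linked by replacements of $01$ by $10$. Each replacement exchanges two cards so that the larger comes first, which raises $H$.

On an atom of $\mathcal F_{r-1}$, the numbers $u_l=H(x_l,y_{j-1})$ are constant, and $X_{lj}$ is the height of $\zeta$ at $u_l$. The atom is the intersection of an event about the first piece of data with an event prescribing the heights of $\zeta$ at $u_1,\dots,u_{i-1}$. So it suffices to show that the law of $\zeta$, given its heights at $u_1,\dots,u_i$, increases stochastically with the last height.

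For two possible values of that height, pick one compatible height function for each. Their pointwise minimum and maximum are ordered, and are compatible with the smaller and the larger value respectively. Run the monotone coupling from them, with no updates at $u_1,\dots,u_i$. The two laws converge to the two conditional laws, which proves (M).

Now put $f_r=\mu(f\mid\mathcal F_r)$. Decompose $\operatorname{Cov}_\mu(f,X_r)$ along the martingale increments of $f$ and of $X_r$. Each term is a conditional covariance of two functions of one coordinate, and both functions are nondecreasing by (M). So each term is nonnegative. Keeping only the $r$-th term gives
$$\operatorname{Cov}_\mu(f,X_r)\ge\mu\big((f_r-f_{r-1})X_r\big).$$
By (M) again, there is an $\mathcal F_{r-1}$-measurable $Z_r\in\mathbb Z+\frac12$ such that $(f_r-f_{r-1})(X_r-Z_r)\ge0$. Since $\mu((f_r-f_{r-1})Z_r)=0$, we obtain
$$\mu\big(|f_r-f_{r-1}|\,|X_r-Z_r|\big)\le\operatorname{Cov}_\mu(f,X_r).$$
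For any $R>0$, at most $4R$ integers lie at distance less than $R$ from a half-integer. Thus $\mu(|X_r-Z_r|<R)\le4R\alpha_r$, and
$$\mu\big(\min(1,|f_r-f_{r-1}|)\big)\le4R\alpha_r+R^{-1}\operatorname{Cov}_\mu(f,X_r).$$
Optimize over $R$, and use $(1-f)_+\le\sum_r\min(1,|f_r-f_{r-1}|)$. ∎

### 7.4 Anticoncentration of the skeleton

**Lemma 10.** *We have $\alpha_{ij}\le CK^2/\sqrt{v_{ij}}$.*

*Proof.* Write $v=v_{ij}$. Changing $X_{ij}$ by $z$, with the other coordinates fixed, adds $z$ to $n_{i,j+1}$ and $n_{i+1,j}$, and subtracts $z$ from $n_{ij}$ and $n_{i+1,j+1}$.

By Lemma 1(3) and the bounds on the block sizes, each of these four entries has mean at least $2M$, where $M=cv/K^2$. Each is a signed sum of four heights at neighboring grid points, so its variance is at most $Cv$ by Lemma 1(2). We may assume $M\ge4$, since otherwise the lemma is trivial. By Chebyshev's inequality, all four entries are at least $M$ outside an event of probability $CK^4/v$.

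Put $\langle n\rangle=1+\lambda^{-1}+\dots+\lambda^{-(n-1)}$ and $\langle n\rangle!=\langle1\rangle\cdots\langle n\rangle$. Replace each card by the index of its label block. The law of the resulting word is proportional to $\lambda^{-\mathrm{inv}}$. Separate the inversions between position blocks from those within position blocks, and sum over the latter using MacMahon's multinomial formula. The probability of a table is then proportional to
$$\lambda^{-\sum_{a<a',\,l>l'}n_{al}n_{a'l'}}\Big/\prod_{a,l}\langle n_{al}\rangle!\,.$$

Fix a table whose four entries above are at least $M$, and let $w(z)$ be this weight after the change by $z$. The sum in the exponent is a quadratic polynomial in $z$ with leading term $z^2$. Moreover $\langle n+1\rangle/\langle n\rangle\le1+1/n$. For $|z|\le\sqrt M$, the four entries stay at least $M/2$, so
$$\log\frac{w(z+1)w(z-1)}{w(z)^2}\ge-2\log\lambda-\frac8M\ge-\frac{12}M.$$
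In the last step we used that $M$ is at most a block size, which gives $M\log\lambda\le2$.

For one choice of sign, $\log w(\pm1)-\log w(0)\ge-6/M$. Summing the second differences in that direction gives $w(\pm z)\ge c\,w(0)$ for $0\le z\le\sqrt M$. So at such a table, the conditional probability of the observed value of $X_{ij}$, given the other coordinates, is at most $C/\sqrt M$. Altogether,
$$\alpha_{ij}\le\min\big(1,\ CK^4/v+CK/\sqrt v\big)\le CK^2/\sqrt v.\qquad∎$$

By (7.3) and Lemma 10, each of the fewer than $K^2$ terms in Lemma 9 is at most $CK(\sqrt N\lambda^{N/2}e^{-\gamma t})^{1/2}$. Inserting this in (7.2) proves Proposition 5. ∎
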